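\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\B{\mathbb{B}}
\def\Mx{\mathcal{M}}
\def\db{\overline\partial}

\begin{document}

\title{Convex domains that are not complete bounded complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 4$ we construct a bounded convex domain in $\C^n$ with $C^\infty$ boundary, arbitrarily close to the ball, which admits no complete bounded holomorphic immersion into any Euclidean space. The same domain carries a $\db$-closed $(0,1)$-form $\alpha$, continuous up to the boundary, for which $\db u=\alpha$ has no bounded solution. Thus sup-norm estimates for $\db$ can fail on smooth convex domains.

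We also prove that a homogeneous complex manifold admits a complete bounded holomorphic immersion if and only if it is a product of balls.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

We write $\B_n$ for the open unit ball of $\C^n$, and $\D=\B_1$. Smooth means $C^\infty$.

A holomorphic immersion $F\colon X\to\C^N$ is \emph{complete} if it maps each divergent path in $X$ to a path of infinite length. Yang \cite{Y} asked in 1977 whether such an immersion can be bounded. His motive was that a bounded example yields a complete submanifold whose holomorphic sectional curvature is \emph{strongly negative}, that is, bounded above by a negative constant.

Jones \cite{J} found examples with $X=\D$. Embedded hypersurfaces were obtained by Alarc\'on and L\'opez \cite{AL} in $\C^2$, and by Globevnik \cite{G} in all dimensions. Alarc\'on, Globevnik and L\'opez \cite{AGL} then gained control of the topology of such hypersurfaces. They ended by asking for control of the complex structure: does $\B_n$ embed in $\B_{n+1}$ as a complete closed hypersurface?

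Behind that question lies a more basic one. \emph{Which complex manifolds occur in Yang's problem at all, in any codimension?} Bordered Riemann surfaces and strongly pseudoconvex domains do, by Alarc\'on and Forstneri\v c \cite{AF}. Drinovec Drnov\v sek \cite{D} embedded the latter completely and properly into balls of large dimension. Products of examples are again examples; see \cite{A} for a survey. On the negative side, the Schwarz lemma forces the infinitesimal Carath\'eodory metric of $X$ to be complete, and we know of no other obstruction in the literature. Every bounded convex domain passes this test. We show that there is a further obstruction, and that it occurs among smooth convex domains.

\begin{theorem}\label{th:main}
Let $n\ge4$ and $0<\epsilon<1$. There is a convex domain $\Omega$ with smooth boundary, $(1-\epsilon)\B_n\subset\Omega\subset\B_n$, with the following properties.
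\begin{enumerate}[\rm (i)]
\item No complete holomorphic immersion of $\Omega$ into any $\C^N$ is bounded, and none has strongly negative holomorphic sectional curvature.
\item There is a $\db$-closed $(0,1)$-form $\alpha$, smooth on $\Omega$ and continuous on $\overline\Omega$, such that every solution of $\db u=\alpha$ on $\Omega$ is unbounded.
\end{enumerate}
\end{theorem}

Part (ii) concerns a classical problem. Bounded $\db$-closed forms have bounded primitives on strongly pseudoconvex domains (Grauert and Lieb \cite{GL}, Henkin \cite{He}), on convex domains of finite type (Diederich, Fischer and Forn\ae ss \cite{DFF}, Cumenge \cite{C}), and on some convex domains of infinite type \cite{FLZ}. Sibony \cite{S1} and Berndtsson \cite{B} gave smooth pseudoconvex counterexamples. As far as we know, the case of general smooth convex domains had remained open.

Strongly pseudoconvex domains also embed properly into balls and polydiscs (Forstneri\v c \cite{F}, L\o w \cite{L}). Sibony \cite{S2} found a smooth pseudoconvex domain with no proper holomorphic map into a bounded convex domain, so his example is necessarily nonconvex. Part (i) shows that convexity does not restore the embedding theorems.

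\begin{corollary}\label{co:proper}
The domain $\Omega$ admits no proper holomorphic map into a ball or a polydisc of any dimension, nor into any finite product of bounded strongly pseudoconvex domains.
\end{corollary}

For homogeneous manifolds we answer the basic question completely.

\begin{theorem}\label{th:hom}
Let $X$ be a connected complex manifold of positive dimension whose automorphism group is transitive. The following are equivalent.
\begin{enumerate}[\rm (a)]
\item $X$ admits a complete bounded holomorphic immersion into some $\C^N$.
\item $X$ admits a complete holomorphic immersion into some $\C^N$ with strongly negative holomorphic sectional curvature.
\item $X$ is biholomorphic to a product of balls.
\end{enumerate}
\end{theorem}

In particular, irreducible bounded symmetric domains of rank at least two are excluded. Broder and Gaussier \cite{BG} recently showed that any manifold satisfying (a) has a complete K\"ahler metric with bisectional curvature at most $-1$. The symmetric domains just excluded nevertheless have such metrics (Proposition \ref{pr:metric}), so the obstruction is not one of intrinsic curvature. We do not settle the question in \cite{AGL} for the ball itself.

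Let us describe the method. We write points of $\C\times\C^d$ as $z=(z_0,z')=x+iy$, and put $\partial_0=\partial/\partial z_0$. The two kinds of immersions in Theorem \ref{th:main} are treated together through the following notion.

\begin{definition}
A holomorphic map $F\colon X\to\C^N$ is a \emph{Bloch map} if $|(F\circ\gamma)'(0)|$ is bounded over all holomorphic discs $\gamma\colon\D\to X$.
\end{definition}

Bounded maps are Bloch maps. By the Ahlfors--Schwarz lemma, so are immersions with strongly negative holomorphic sectional curvature. The property is biholomorphically invariant and passes to submanifolds.

Our local models are tubes $\{y_0>\phi(y')\}$ with $\phi$ convex. To make the paths ending on a flat face of the boundary long, a map must oscillate at frequencies normal to that face. Suppose that many faces share a vertex. All their oscillations are then present over the vertex, where they are orthogonal. By Plancherel's theorem, most faces receive only a small amplitude. The first step is to arrange such an overlap at every scale while keeping $\phi$ smooth.

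\begin{theorem}[Short paths]\label{th:short}
There is a smooth convex function $\phi\colon\R^3\to\R$ such that every Bloch map $F$ on
\[
W=\{z\in\C^4\colon |x|<4,\ |y'|<4,\ 0<y_0-\phi(y')<2\}
\]
satisfies, for some $x$ and $p$ with $|x|<1$ and $|p|\le1$,
\begin{equation}\label{eq:short}
\int_0^1\big|\partial_0F\big(x+i(\phi(p)+\delta,p)\big)\big|\,d\delta<\infty .
\end{equation}
The same conclusion, with $\phi(p)=|p|$, holds for Bloch maps on the tube $\mathcal T=\{z\in\C^3\colon y_0>|y'|\}$.
\end{theorem}

In the second step we use faces which overlap heavily at both ends and hardly at all in the middle. Cutting off their oscillations in the middle gives a bounded form, but any primitive must be large at one of the ends.

\begin{theorem}[Large solutions]\label{th:large}
For every sufficiently large integer $L$ there are a smooth convex function $\psi\colon\R^3\to\R$, a compact set
\[
K\subset\{z\in\C^4\colon y_0>\psi(y'),\ x'\in[-3L,3L]^3,\ y'\in[0,1]^3\},
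\]
and a smooth $\db$-closed form $A\,d\bar z_3$ on $\C^4$, supported in $\{\frac13\le y_3\le\frac23\}$, such that:
\begin{enumerate}[\rm (i)]
\item $|D^lA|\le C_lL^{8l}e^{\psi(y')-y_0}$ for all $l\ge0$.
\item Every solution of $\db u=A\,d\bar z_3$ near $K$ satisfies $\max_K|u|\ge cL^2$.
\end{enumerate}
The constants $c>0$ and $C_l$ do not depend on $L$.
\end{theorem}

These theorems are proved in Sections \ref{sec:short} and \ref{sec:large}. In Section \ref{sec:main} we insert all the models into one smooth boundary, following the general plan of Sibony's examples, and deduce the main results. The geometry is inspired by the overlapping rectangles in Fefferman's work on the disc multiplier \cite{Fe}. For symmetric domains, a gain of regularity like the one we use on $\mathcal T$ is implicit in the norm formulas of Faraut and Kor\'anyi \cite{FK}.

\section{The Short Paths Theorem}\label{sec:short}

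For $Q\subset\R^{1+d}$ let $T_Q=\R^{1+d}+iQ$. We denote by $\|g\|_y$ the $L^2$ norm of $x\mapsto g(x+iy)$ on $\R^{1+d}$. All maps in this section take values in a fixed $\C^N$. We start with the orthogonality estimate.

\begin{lemma}\label{lem:fan}
Let $Q\subset\R^{1+d}$ be open and convex, and let $g$ be holomorphic on $T_Q$ with $\|g\|_y\le1$ for all $y\in Q$. Let $\delta,\rho>0$, let $v,p_1,\dots,p_M\in\R^d$, and let $\ell_1,\dots,\ell_M$ be affine functions on $\R^d$ such that:
\begin{enumerate}[\rm (a)]
\item $\ell_a(v)$ does not depend on $a$.
\item $|\nabla\ell_a-\nabla\ell_b|\ge 2M^2\delta/\rho$ whenever $a\ne b$.
\item $(\ell_a(q)+h,q)\in Q$ if $\delta/2\le h\le3\delta$ and either $q\in\{v,2p_a-v\}$ or $|q-p_a|\le\rho$.
\end{enumerate}
Then, for any $h_1,\dots,h_M\in[\frac34\delta,2\delta]$,
\[
\frac1M\sum_{a=1}^M\|\partial_0g\|^2_{(\ell_a(p_a)+h_a,\,p_a)}\le \frac{C}{\delta^2\sqrt M},
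\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
By the Paley--Wiener theorem for tubes \cite[Ch.\ III, Theorem 2.3]{SW}, $g$ is a Fourier--Laplace transform. Hence there is a positive measure $\sigma$, in the variable $\xi=(k,\xi')\in\R\times\R^d$, with
\[
\|g\|_y^2=\int e^{-2\langle\xi,y\rangle}d\sigma,\qquad
\|\partial_0g\|_y^2=\int k^2e^{-2\langle\xi,y\rangle}d\sigma\qquad(y\in Q).
\]
Put
\[
E_a(q)=e^{-2k\ell_a(q)-2\langle\xi',q\rangle}\big(e^{-k\delta}+e^{-6k\delta}\big).
\]
Then $\int E_a(q)\,d\sigma\le2$ for each point $q$ listed in (c). Considering $k\ge0$ and $k<0$ separately, we see that
\[
(k\delta)^2e^{-2kh_a}\le C\min\{1,(k\delta)^2\}\big(e^{-k\delta}+e^{-6k\delta}\big).
\]
So it suffices to bound the mean over $a$ of $\int\min\{1,(k\delta)^2\}E_a(p_a)\,d\sigma$ by $CM^{-1/2}$. We cover the frequency space by three sets.

The set $\{|k|\delta\le1/M\}$ contributes at most $2/M^2$.

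On the set $\{|k\nabla\ell_a+\xi'|>M/\rho\}$ we have $E_a(p_a)\le e^{-2M/\sqrt d}E_a(q)$ for at least one of the $2d$ points $q$ obtained by moving $p_a$ a distance $\rho$ along a coordinate axis. This set contributes at most $4d\,e^{-2M/\sqrt d}$.

There remains
\[
\Gamma_a=\{|k|\delta>1/M,\ |k\nabla\ell_a+\xi'|\le M/\rho\}.
\]
The sets $\Gamma_a$ are pairwise disjoint by (b), and $E=E_a(v)$ is independent of $a$ by (a). Since $E_a(p_a)^2=E\cdot E_a(2p_a-v)$, two applications of the Cauchy--Schwarz inequality give
\[
\frac1M\sum_a\int_{\Gamma_a}E_a(p_a)\,d\sigma
\le\frac1M\sum_a\Big(2\int_{\Gamma_a}E\,d\sigma\Big)^{1/2}\le\frac2{\sqrt M}.\qedhere
\]
\end{proof}

The domain $W$ is only a bounded piece of a tube. Over a small base, the next lemma lets us pass to the whole tube.

\begin{lemma}\label{lem:local}
Let $0<\tau,\eta<\frac12$ satisfy $\kappa:=e^{-1/(8\tau^2)}\le\eta^5$. Let $Q'\subset\R^4$ be an open convex subset of a ball of radius $\tau$, and let $F$ be holomorphic with $|F|\le1$ on $\{|x|<3\}+iQ'$. There is a holomorphic map $g$ on $T_{Q'}$ such that
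\[
\|g\|_y\le C,\qquad \sup_{|x|\le1}|\partial_0(g-F)(x+iy)|\le C
\]
whenever $y\in Q'$ has distance at least $\eta$ from the boundary of $Q'$. Here $C$ is independent of $\tau$, $\eta$, $Q'$ and $F$.
\end{lemma}

\begin{proof}
Translate so that the ball is centered at $0$, and consider the entire function
\[
\omega(z)=\frac1{\pi^2\tau^4}\int_{s\in\R^4,\ |s|<2}\exp\Big(-\tau^{-2}\sum_{j}(z_j-s_j)^2\Big)\,ds .
\]
The same integral over all of $\R^4$ equals $1$. Hence on $T_{Q'}$ we have $|\omega|\le e$. Moreover, $|\omega-1|\le C\kappa$ where $|x|\le\frac32$, and $|\omega|\le C\kappa$ where $|x|\ge\frac52$.

Fix a cutoff function $\chi(x)$ supported in $\{|x|<3\}$ and equal to $1$ on $\{|x|\le\frac52\}$. The form $\db(\chi\omega F)=\omega F\,\db\chi$ has norm at most $C\kappa$ in $L^2(T_{Q'})$. H\"ormander's theorem \cite[Lemma 4.4.1]{Ho}, with the bounded strongly plurisubharmonic weight $|y|^2$, gives $u$ such that $\|u\|_{L^2(T_{Q'})}\le C\kappa$ and $g=\chi\omega F-u$ is holomorphic.

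By the mean value inequality, $\|g\|_y^2$ is at most an average of $\|g\|_{y+s}^2$ over $|s|<\eta$, with respect to a probability density bounded by $C\eta^{-4}$. Thus $\|g\|_y^2\le C+C\eta^{-4}\kappa^2$. On $\{|x|<\frac32\}+iQ'$, the holomorphic map $g-F=(\omega-1)F-u$ has $L^2$ norm at most $C\kappa$. The Cauchy estimates bound its derivative at the points in question by $C\eta^{-5}\kappa$.
\end{proof}

We shall use the regularized maximum (cf.\ \cite[Lemma I.5.18]{De}). Fix a smooth even probability density $\beta$ supported in $[-1,1]$, and for $t>0$ set
\[
\Mx_t(s_1,\dots,s_M)=\int\max_j\,(s_j+t\theta_j)\prod_j\beta(\theta_j)\,d\theta .
\]
This function is smooth, convex, nondecreasing in each variable, and $1$-Lipschitz for the maximum norm. It lies between $\max_j s_j$ and $\max_j s_j+t$, and it equals $s_j$ if $s_j$ exceeds every other entry by at least $2t$. Its partial derivatives of order $l\ge1$ are bounded by $C_lt^{1-l}$, independently of $M$. To see this, let one derivative fall on the maximum and the others on the densities.

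\subsection*{Construction of $\phi$}
Put
\[
r_m=2^{-2m^2},\qquad \epsilon_m=2^{-m^4}.
\]
Since $\epsilon_{m+1}/\epsilon_m\le2^{-4m^3}$, this ratio absorbs any factor of size $2^{O(m^2)}$. We take $m_0$ so large that the numerical inequalities below hold for all $m\ge m_0$.

Consider a rooted tree whose root has level $m_0$, and in which each node of level $m$ has $2^m$ children, of level $m+1$. To each node $w$ we attach a point $v_w\in\R^3$, a unit vector $e_w$, and an affine function $\ell_w$. For the root we take $v_w=0$, $\ell_w=0$ and any $e_w$. If $w$ has level $m$, the vectors $e_a$ of its children $a$ are the vertices of a regular $2^m$-gon inscribed in the unit circle of the plane $e_w^\perp$. We set
\[
v_a=v_w+\tfrac12r_me_a,\qquad \lambda_a(q)=\epsilon_m\langle e_a,q-v_w\rangle,\qquad \ell_a=\ell_w+\lambda_a .
\]
Because consecutive vectors are orthogonal,
\begin{equation}\label{eq:vertex}
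\lambda_a(v_w)=\lambda_b(v_w)=0\quad\text{for all children $a$ and grandchildren $b$ of $w$}.
\end{equation}
Thus two successive generations of faces share a vertex. This is what will allow us to cover all scales without gaps.

Let $B_w$ and $2B_w$ be the closed balls with center $v_w$ and radii $r_m$ and $2r_m$. Then $2B_a\subset B_w$, and all these balls lie in the unit ball. Distinct children $a,a'$ of $w$ satisfy $|e_a-e_{a'}|\ge4\cdot2^{-m}$. Hence
\begin{equation}\label{eq:gap}
\lambda_a-\lambda_{a'}\ge\epsilon_m\big(\tfrac14r_m|e_a-e_{a'}|^2-4r_{m+1}\big)\ge\epsilon_mr_{m+1}\ge14\epsilon_{m+1}\quad\text{on }2B_a .
\end{equation}

\begin{claim}\label{cl:smooth}
There are smooth, convex, $1$-Lipschitz functions $\phi_w$ on $\R^3$ such that, for $w$ of level $m$, we have $|\phi_w|\le6\epsilon_m$ on the unit ball and
\begin{equation}\label{eq:rec}
\phi_w=\Mx_{\epsilon_{m+2}}\big((\lambda_a+\phi_a)_{a\text{ a child of }w}\big).
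\end{equation}
\end{claim}

\begin{proof}
Set $\phi_w^J=0$ at level $J$, and define $\phi^J_w$ at smaller levels by \eqref{eq:rec}. These functions are smooth and convex. Their Lipschitz constants are at most $\sum_{j\ge m}\epsilon_j\le1$, and $|\phi_w^J(q)|\le2(|q|+2)\epsilon_m$. As $\Mx_t$ is $1$-Lipschitz, we get $|\phi_w^{J'}(q)-\phi_w^J(q)|\le2(|q|+2)\epsilon_J$ for $J'>J$. So the limits $\phi_w$ exist, and only their smoothness needs proof.

Fix $\nu\ge1$, and put $\Lambda_m=2^{10m^3}$ and $t=\epsilon_{m+2}$. Suppose that
\begin{equation}\label{eq:in}
\sum_a|D^l(\lambda_a+\phi^J_a)|\le t\Lambda_m^l\qquad(1\le l\le\nu).
\end{equation}
By the chain rule, a derivative of $\phi_w^J$ of order $l$ is a sum over the partitions of the $l$ differentiations. A partition into blocks of sizes $l_1,\dots,l_s$ contributes at most $C_st^{1-s}\prod_j t\Lambda_m^{l_j}$. Therefore
\begin{equation}\label{eq:out}
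|D^l\phi_w^J|\le A_\nu\,\epsilon_{m+2}\Lambda_m^l\qquad(1\le l\le\nu),
\end{equation}
with $A_\nu$ depending only on $\nu$.

Conversely, if \eqref{eq:out} holds at level $m+1$, the left side of \eqref{eq:in} is at most $2^m(\epsilon_m+A_\nu\epsilon_{m+3}\Lambda_{m+1}^l)$. Now
\[
\epsilon_m/\epsilon_{m+2}=2^{8m^3+O(m^2)},\qquad \epsilon_{m+3}/\epsilon_{m+2}\le2^{-4m^3},\qquad \Lambda_{m+1}/\Lambda_m=2^{O(m^2)} .
\]
So \eqref{eq:in} follows, provided $m\ge m_1(\nu)$. By descending induction, \eqref{eq:out} holds at all levels $m\ge m_1(\nu)$, uniformly in $J$. The remaining levels involve finitely many compositions with fixed smooth functions. Hence each sequence $(\phi_w^J)_J$ is locally bounded in $C^\nu$ for every $\nu$, and $\phi_w$ is smooth.
\end{proof}

We let $\phi$ be the function attached to the root.

\begin{claim}\label{cl:flat}
Let $b$ be a grandchild of a node $w$ of level $m$, and let $p\in B_b$. Then $|\phi-\ell_b|\le36\epsilon_{m+2}$ on $2B_b$ and at the points $v_w$ and $2p-v_w$.
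\end{claim}

\begin{proof}
By \eqref{eq:gap} and \eqref{eq:rec}, $\phi_w=\lambda_a+\phi_a$ on $2B_a$ for each child $a$ of $w$. Induction from the root gives $\phi=\ell_w+\phi_w$ on $2B_w$, for every node $w$. In particular, $|\phi-\ell_b|\le6\epsilon_{m+2}$ on $2B_b$.

Let $H$ be the maximum of the functions $\ell_{b'}$ over all grandchildren $b'$ of $w$. Using \eqref{eq:rec} twice, we get $|\phi-H|\le8\epsilon_{m+2}$ on $2B_w$. Hence $0\le(H-\ell_b)(p)\le14\epsilon_{m+2}$. By \eqref{eq:vertex}, $H-\ell_b$ is positively homogeneous of degree one about $v_w$. So it vanishes at $v_w$ and is at most $28\epsilon_{m+2}$ at $2p-v_w$. Both points lie in $2B_w$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:short}]
Let $F$ be a Bloch map on $W$. Constants may now depend on $F$. Write $h=y_0-\phi(y')$. Discs in the $z_0$ direction show that $|\partial_0F|\le C/h$ for $|x|,|y'|\le3$ and $0<h\le1$. Hence $|F|\le C\log(2/h)$ there.

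Each infinite branch of the tree determines a point $p$, the intersection of its balls. Choose a branch at random, selecting a child uniformly at each node, and let $\mathbb E$ denote expectation. Put
\[
I(\delta)=\mathbb E\int_{|x|<1}\big|\partial_0F\big(x+i(\phi(p)+\delta,p)\big)\big|^2dx,
\qquad \delta_m=\sqrt{\epsilon_m\epsilon_{m+1}} .
\]
We claim that
\begin{equation}\label{eq:I}
I(\delta)\le Cm^8\,2^{-m/2}\delta^{-2}\qquad\text{for }\delta_{m+1}\le\delta\le\delta_m .
\end{equation}
Fix such a $\delta$, and note that
\begin{equation}\label{eq:range}
2^{2m^3}\epsilon_{m+2}\le\delta\le2^{-2m^3}\epsilon_m .
\end{equation}
Fix a node $w$ of level $m$, put $y_*=(\phi(v_w),v_w)$, and consider the convex sets
\begin{align*}
Q'&=\{|y-y_*|<2^{-m},\ y_0>\phi(y')+\delta/8\},\\
Q&=\{|y-y_*|<2^{-m-1},\ y_0>\phi(y')+\delta/4\}.
\end{align*}
The points of $Q$ have distance at least $\delta/16$ from the boundary of $Q'$, and $|F|\le Cm^4$ on $\{|x|<3\}+iQ'$. Since $\delta\ge2^{-(m+2)^4}$, Lemma \ref{lem:local} applies with $\tau=2^{-m}$ and $\eta=\delta/16$. It gives a holomorphic map $g$ on $T_Q$ with
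\[
\|g\|_y\le Cm^4,\qquad \sup_{|x|\le1}|\partial_0(g-F)(x+iy)|\le Cm^4\qquad(y\in Q).
\]

For each of the $M=2^m$ children $a$ of $w$, select any branch through $a$. Let $p_a$ be its point, and let $b(a)$ be the child of $a$ lying on it. We check the hypotheses of Lemma \ref{lem:fan} for $v=v_w$, $\rho=r_{m+2}$ and the functions $\ell_{b(a)}$. Condition (a) is \eqref{eq:vertex}. For $a\neq a'$ we have, by \eqref{eq:range},
\[
|\nabla\ell_{b(a)}-\nabla\ell_{b(a')}|\ge4\cdot2^{-m}\epsilon_m-2\epsilon_{m+1}\ge2^{-m}\epsilon_m\ge2M^2\delta/\rho ,
\]
which is (b). The points $q$ in (c) lie in $2B_w$. By Claim \ref{cl:flat} and \eqref{eq:range} they satisfy $|\phi(q)-\ell_{b(a)}(q)|<\delta/4$. This gives (c), and it shows that $h_a=\phi(p_a)+\delta-\ell_{b(a)}(p_a)$ lies in $[\frac34\delta,2\delta]$. The lemma yields
\[
\frac1M\sum_a\int_{|x|<1}\big|\partial_0F\big(x+i(\phi(p_a)+\delta,p_a)\big)\big|^2dx
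\le Cm^8\big(2^{-m/2}\delta^{-2}+1\big).
\]
Averaging over the selected branches, and then over $w$, proves \eqref{eq:I}.

Since $\log(\delta_m/\delta_{m+1})\le Cm^3$, we conclude that
\[
\int_0^{\delta_{m_0}}\sqrt{I(\delta)}\,d\delta\le C\sum_m m^72^{-m/4}<\infty .
\]
By the Cauchy--Schwarz inequality and Fubini's theorem, \eqref{eq:short} holds for almost every $x$ with $|x|<1$ and almost every branch.

Now let $F$ be a Bloch map on $\mathcal T$. For small $\delta>0$ put $Q=\{|y'|+\delta/8<y_0<3\}$. We have $|dF|\le C/(y_0-|y'|)$. Integrating first within $\{y_0=5\}$ and then in the $y_0$ direction gives $|F|\le C(|x|+\log(1/\delta))$ on $T_Q$. Therefore the map
\[
g=\frac{F}{(z_0+i)^2(z_0+z_1+i)^2(z_0+z_2+i)^2}
\]
satisfies $\|g\|_y\le C\log(1/\delta)$ on $Q$.

Take $v=0$, $\rho=\sqrt\delta/2$ and $M=\lfloor\delta^{-1/6}\rfloor$. Let the $p_a$ be the vertices of a regular $M$-gon on the unit circle, and let $\ell_a=\langle p_a,\cdot\rangle$. Condition (a) of Lemma \ref{lem:fan} is clear, and (b) holds since $4/M\ge4M^2\sqrt\delta$. Condition (c) holds since $|q|-\ell_a(q)\le\rho^2=\delta/4$ at the points concerned. Apply the lemma with $h_a=\delta$ and average over rotations of the polygon. The mean of $\|\partial_0g\|_{(1+\delta,p)}$ over $|p|=1$ is then at most $C\delta^{-1+1/24}\log(1/\delta)$, which is integrable at $0$. Since $|\partial_0F|\le C(|\partial_0g|+|g|)$ on bounded subsets of $\mathcal T$, \eqref{eq:short} follows as before.
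\end{proof}

\section{The Large Solutions Theorem}\label{sec:large}

\begin{proof}[Proof of Theorem \ref{th:large}]
Put $M=L^4$. For $a,b\in\{1,\dots,M\}$ let $n_{ab}=(2Ma,\,2Mb,\,a^2-b^2)$, and define
\begin{align*}
\lambda_{ab}(y')&=n_{ab}\cdot y'-a^2=\big(2May_1-a^2(1-y_3)\big)+\big(2Mby_2-b^2y_3\big),\\
f_{ab}(z)&=\exp\big(iz_0-i\,n_{ab}\cdot z'-a^2\big).
\end{align*}
The functions $f_{ab}$ are entire, and $|f_{ab}|=e^{\lambda_{ab}(y')-y_0}$. Let $\psi=\Mx_1((\lambda_{ab})_{a,b})$. Fix a smooth function $\chi\colon\R\to[0,1]$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$, and set
\[
U=\chi(y_3)\sum_{a,b}f_{ab},\qquad A\,d\bar z_3=\db U .
\]

Let $\frac13\le y_3\le\frac23$. Then $\lambda_{ab}(y')$ is the sum of a sequence in $a$ and a sequence in $b$, each with second differences at most $-\frac23$. At $j$ steps from its maximum, such a sequence has dropped by at least $j(j-1)/3$. Hence $\sum_{a,b}|f_{ab}|\le Ce^{\psi(y')-y_0}$ on this slab. As $|n_{ab}|\le3L^8$, property (i) follows.

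To define $K$, consider the following points of $\R^4$:
\[
P_a=(a^2+2,\ a/M,\ 0,\ 0),\qquad R_b=(b^2+2,\ 0,\ b/M,\ 1).
\]
At $y=(1-t)P_a+tR_b$, where $0\le t\le1$, we have
\[
\lambda_{a'b'}(y')=y_0-2-(1-t)(a-a')^2-t(b-b')^2 .
\]
So over the segment $[P_a,R_b]$ we have $y_0\ge\psi(y')+1$ and $|f_{ab}|=e^{-2}$. Let
\[
\Pi=[-LM^2,LM^2]\times[-L,L]^3,\qquad K=3\Pi+i\bigcup_{a,b}\,[P_a,R_b].
\]

Suppose that $\db u=\db U$ near $K$, and put $S=\max_K|u|$. Near $2\Pi+i[P_a,R_b]$ define
\[
u_{ab}(z)=\frac1{\pi^2}\int_{[0,\pi]^2}\frac{u}{f_{ab}}\big(z+(0,s_1,s_2,0)\big)\,ds .
\]
As functions of $(x_1,x_2)$, the $f_{ab}$ are multiples of distinct characters of period $\pi$. This has two consequences. First, the same operation applied to $U$ gives $\chi(y_3)$. Since $U-u$ is holomorphic, so is
\[
G_{ab}=\chi(y_3)-u_{ab}.
\]
Second, Bessel's inequality gives, for $x\in2\Pi$,
\begin{equation}\label{eq:bessel}
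\sum_b|u_{ab}(x+iP_a)|^2\le e^4S^2,\qquad \sum_a|u_{ab}(x+iR_b)|^2\le e^4S^2 .
\end{equation}

Let $x\in\Pi$ and $V=R_b-P_a$, and note that $sV\in\Pi$ for $-L\le s\le L$. Apply Cauchy's theorem to
\[
\zeta\mapsto e^{-\zeta^2}G_{ab}(x+iP_a+\zeta V)
\]
on the rectangle $[-L,L]+i[0,1]$. We have $G_{ab}=1-u_{ab}$ on the lower side, $G_{ab}=-u_{ab}$ on the upper side, and $|G_{ab}|\le1+e^2S$ throughout. Since $\int_{-L}^Le^{-s^2}ds\ge1$, we obtain
\[
1\le\int_{-L}^Le^{1-s^2}\big(|u_{ab}(x+sV+iP_a)|+|u_{ab}(x+sV+iR_b)|\big)\,ds+2e^{1-L^2}(1+e^2S).
\]
Now average over $x\in\Pi$. As $\Pi+sV\subset2\Pi$, and $2\Pi$ has $16$ times the volume of $\Pi$,
\[
1\le\frac{C}{\operatorname{vol}(2\Pi)}\int_{2\Pi}\big(|u_{ab}(x+iP_a)|+|u_{ab}(x+iR_b)|\big)\,dx+Ce^{-L^2}(1+S).
\]
Finally, average over $a$ and $b$. By \eqref{eq:bessel} and the Cauchy--Schwarz inequality,
\[
1\le CS/\sqrt M+Ce^{-L^2}(1+S).
\]
Since $\sqrt M=L^2$, this proves (ii) for large $L$.
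\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{th:main}]
We use coordinates $(z_0,z',z'')\in\C\times\C^3\times\C^{n-4}$. Fix $R\ge200$ with $(R-2)/(R+1)>1-\epsilon$.

Take a power of $4$, say $L_0$, such that Theorem \ref{th:large} holds for $L\ge L_0$. For $m\ge1$ let $L_m=4^mL_0$, and let $\psi_m$, $K_m$, $A_m$ be the objects that the theorem gives for $L=L_m$. Put
\[
I_m=[1/L_m,2/L_m],\qquad \varphi_m(y')=\psi_m\big(L_my'-(0,0,1)\big).
\]
With $\phi$ from Theorem \ref{th:short}, put $I_0=[-9,-1]$ and $\varphi_0(y')=\phi(y'+(0,0,5))$. Let $\Sigma_m=\{|y'|\le R+1,\ y_3\in I_m\}$ for $m\geq0$.

Write $I_m=[s_m,t_m]$, and let $2d_m>0$ be the distance from $I_m$ to the union of the other intervals. If $\mu_m$ is large enough, the smooth convex function
\[
\Phi_m=\Mx_1\big(\varphi_m,\ \mu_m(s_m-d_m-y_3),\ \mu_m(y_3-t_m-d_m)\big)
\]
equals $\varphi_m$ on $\Sigma_m$ and is affine on each $\Sigma_j$ with $j\ne m$. Choose numbers $0<\eta_m\le1/L_m$ so small that:
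\begin{itemize}
\item the series $\Phi=\sum_{m\ge0}\eta_m\Phi_m$ converges in $C^\infty_{\rm loc}(\R^3)$;
\item the $C^1$ norms of its terms on $\{|y'|\le R+1\}$ add up to at most $1/100$;
\item $\eta_0|z_0|\le\frac12$ on $W$, and $\eta_m|z_0|\le\frac12$ on $K_m$ for $m\ge1$.
\end{itemize}
On $\Sigma_m$ we then have $\Phi(y')=c_m\cdot y'+c_m'+\eta_m\varphi_m(y')$, where the affine part has $C^1$ norm at most $1/100$.

Let $o=(iR,0,0)$, and define
\[
\Omega=\big\{z\in\C^n\colon\Mx_1\big(\Phi(y')-y_0,\ |z-o|^2-(R+1)^2\big)<0\big\}.
\]
The defining function is smooth and convex and takes negative values, so $\Omega$ is convex with smooth boundary. The domain lies between the balls with center $o$ and radii $R-2$ and $R+1$. A translation and a dilation therefore put it between $(1-\epsilon)\B_n$ and $\B_n$. Moreover, $\Omega\subset\{y_0>\Phi(y')\}$, and these two sets coincide within $\{|z|<12\}$.

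Define complex affine maps $\Theta_m\colon\C^n\to\C^4$, $z\mapsto\tilde z$, by
\[
\tilde z_0=\frac{z_0-c_m\cdot z'-ic_m'}{\eta_m},\qquad
\tilde z'=\begin{cases}z'+(0,0,5i),&m=0,\\ L_mz'-(0,0,i),&m\ge1.\end{cases}
\]
Over $\Sigma_m$ we have
\begin{equation}\label{eq:height}
y_0-\Phi(y')=\eta_m\big(\tilde y_0-\varphi_m(y')\big).
\end{equation}
Each $\Theta_m$ is an isomorphism on $\{z''=0\}$. The preimages there of $W$ (for $m=0$) and of $K_m$ (for $m\ge1$) lie over $\Sigma_m$ and inside $\{|z|<12\}$. By \eqref{eq:height} they are contained in $\Omega$.

Let $F$ be a Bloch map on $\Omega$. Apply Theorem \ref{th:short} to its restriction to the copy of $W$. We obtain a segment in $\Omega$ whose image has finite length, and by \eqref{eq:height} this segment ends on the boundary of $\Omega$. So $F$ is not complete, which proves (i).

For (ii), set
\[
\alpha=\sum_{m\ge1}\frac1m(A_m\circ\Theta_m)\,d\bar z_3
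=\sum_{m\ge1}\frac1{mL_m}\,\Theta_m^*(A_m\,d\bar z_3).
\]
The terms are $\db$-closed and have disjoint supports. By \eqref{eq:height} and Theorem \ref{th:large}(i), the $m$-th term is at most $C_0/m$ on $\overline\Omega$. Hence $\alpha$ is continuous on $\overline\Omega$. On a compact subset of $\Omega$ we have $y_0-\Phi(y')\ge h>0$. There each derivative of the $m$-th term is bounded by a constant times a fixed power of $1/\eta_m$ times $e^{-h/\eta_m}$. So $\alpha$ is smooth and $\db$-closed on $\Omega$.

Suppose that $\db u=\alpha$. Near the copy of $K_m$ only the $m$-th term is present, so Theorem \ref{th:large}(ii) applies to $mL_mu$. It gives $\sup_\Omega|u|\ge cL_m/m$ for every $m$, and $u$ is unbounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:proper}]
Each target $Y$ in the statement has a complete bounded holomorphic immersion $F$; this follows from \cite{J,D} by taking products. If $f\colon\Omega\to Y$ were proper and holomorphic, then $z\mapsto(z,F(f(z)))$ would be a complete bounded holomorphic immersion of $\Omega$.
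\end{proof}

For Theorem \ref{th:hom} we recall two structure theorems.

By Nakajima \cite{N}, together with the classical theory \cite{PS}, a homogeneous Kobayashi hyperbolic manifold is biholomorphic to an affinely homogeneous Siegel domain
\[
\mathcal S=\{(z,u)\in\C^k\times\C^l\colon \operatorname{Im}z-H(u,u)\in V\}.
\]
Here $V\subset\R^k$ is an open convex cone containing no line, and $H$ is a $\C^k$-valued Hermitian form with $H(u,u)\in\overline V\setminus\{0\}$ for $u\ne0$. Affine homogeneity means that the following group $\mathcal G$ is transitive on $V$. It consists of the linear automorphisms $T$ of $V$ for which there is $B\in GL_l(\C)$ with $H(Bu,Bu)=TH(u,u)$ for all $u$.

By Ishi \cite{I}, a homogeneous cone is linearly isomorphic to the set of positive definite elements of a space of real symmetric block matrices of the following kind. The diagonal blocks are arbitrary scalar matrices $s_jI$. For $j>j'$ the block in position $(j,j')$ ranges independently over a linear space $\mathcal V_{jj'}$, and $EE^t$ is a scalar matrix for each $E\in\mathcal V_{jj'}$.

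\begin{proof}[Proof of Theorem \ref{th:hom}]
The implication (c)$\Rightarrow$(a) follows from \cite{J,D} by taking products. The implication (a)$\Rightarrow$(b) is Yang's observation \cite{Y}. One composes with $\zeta\mapsto(\zeta,\zeta_1^2,\dots,\zeta_N^2)$, whose induced metric has strongly negative holomorphic sectional curvature on bounded sets, and uses that this curvature decreases on submanifolds.

Assume (b). Then $X$ has a complete Bloch immersion. The Kobayashi metric dominates a multiple of the induced metric, so $X$ is hyperbolic and we may take $X=\mathcal S$.

Suppose that some $\mathcal V_{jj'}$ is nonzero, and choose $E$ in it with $EE^t=I$. Consider the matrices whose $(j,j')$ block is $sE$, whose other blocks below the diagonal vanish, and whose diagonal blocks are $I$ except for $s_jI$ and $s_{j'}I$. Such a matrix is positive definite exactly when $s_{j'}>0$ and $s_js_{j'}>s^2$. Thus $V$ meets an affine $3$-space $v_0+P$ in a circular cone. The closed submanifold
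\[
\mathcal S\cap\{u=0,\ z\in iv_0+P+iP\}
\]
is then biholomorphic to $\mathcal T$. It inherits a complete Bloch immersion, contrary to Theorem \ref{th:short}.

Hence $V=(0,\infty)^k$. The components $H_1,\dots,H_k$ of $H$ are positive semidefinite, and we may choose coordinates in which $\sum_j H_j=I$. The diagonal elements of $\mathcal G$ have finite index in $\mathcal G$, so they have finitely many orbits on $V$. They thus form a subgroup of finite index in the divisible group $(0,\infty)^k$, which must be the whole group.

So for each $t\in(0,\infty)^k$ there is $B$ with $B^*H_jB=t_jH_j$ for all $j$. It follows that the polynomial $t\mapsto\det\sum_j t_jH_j$ is multiplicative. In particular, $\det(I+(t_j-1)H_j)$ is a power of $t_j$, and $H_j$ has no eigenvalues other than $0$ and $1$. Orthogonal projections with sum $I$ have mutually orthogonal ranges. Therefore $\mathcal S$ is the product of the domains $\{\operatorname{Im}z_j>|u_j|^2\}$, with $u_j$ in the range of $H_j$. Each factor is biholomorphic to a ball, and (c) holds.
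\end{proof}

The following complement was announced in the introduction. For products of balls it also follows from \cite{BG}.

\begin{proposition}\label{pr:metric}
Every bounded symmetric domain has a complete K\"ahler metric with holomorphic bisectional curvature at most $-1$.
\end{proposition}

\begin{proof}
Realize the domain as the unit ball of a norm, and let $\mathcal K$ be its Bergman kernel on the diagonal. Put
\[
\varphi(z)=\sum_{j\ge1}8^{-j}\log\mathcal K(\varrho_jz),\qquad \varrho_j=1-e^{-4^j}.
\]
This function is bounded, since $|\log\mathcal K(\varrho_jz)|\le C4^j$. The metric $i\partial\db\varphi$ has nonpositive bisectional curvature, being a sum of such metrics. The Bergman metric dominates the Carath\'eodory metric, so a divergent path from $0$ has length at least $c\,8^{-j/2}4^j$ for every $j$. Thus $i\partial\db\varphi$ is complete.

Let $\varphi$ be any K\"ahler potential, with connection $\nabla$ and curvature tensor $\mathcal R$. Let $Z$ be a local holomorphic vector field and $Y$ a tangent vector. Put $s=Z\varphi$ and $b=Y\varphi$. The squared length of $Z$ for the potential $e^\varphi$ is $e^\varphi(|Z|^2+|s|^2)$, and differentiation gives
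\begin{multline*}
e^{-\varphi}\,\partial_Y\db_Y\big(e^\varphi(|Z|^2+|s|^2)\big)
=|\nabla_YZ+bZ+sY|^2+|Ys+bs|^2\\
+|\langle Z,Y\rangle|^2+|Z|^2|Y|^2-\mathcal R(Z,\bar Z,Y,\bar Y).
\end{multline*}
Take $Z$ to be parallel at the given point for the new metric. If the old bisectional curvature is nonpositive, the new curvature tensor on $(Z,\bar Z,Y,\bar Y)$ is at most $-e^\varphi|Z|^2|Y|^2$.

Hence $\varphi_1=e^\varphi$ is again a bounded potential of a complete metric with nonpositive bisectional curvature. In addition, $\partial\varphi_1$ is bounded in that metric. So the metrics with potentials $\varphi_1$ and $e^{\varphi_1}$ are uniformly equivalent. The same estimate now bounds the bisectional curvature of the latter by a negative constant, and it remains to rescale.
\end{proof}

Our smooth examples use three real dimensions in the base, and their boundaries contain analytic discs. This leaves the following open.

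\begin{question}
Does every smoothly bounded convex domain in $\C^2$ or $\C^3$ admit a complete bounded holomorphic immersion? Does every bounded pseudoconvex domain of finite type?
\end{question}

\end{document}
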